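\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\SR}{\mathsf{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\oZ}{\mathring{Z}}
\newcommand{\Waf}{W_{\mathrm{af}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
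\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rema}[thm]{Remark}

\title[Differential forms on semi-infinite flag manifolds]{Differential forms on semi-infinite flag manifolds\\ and the Braverman--Finkelberg--Shiraishi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Braverman, Finkelberg, and Shiraishi conjectured that Macdonald polynomials are, up to an explicit scalar, the Euler characteristics of certain perverse coherent sheaves on the semi-infinite flag manifold, namely the minimal extensions of the sheaves of differential forms. We identify these extensions, in all Lie types, with the Du Bois complexes. As an application, we prove the conjecture with a corrected scalar, and we show that the original scalar is incorrect whenever the rank is at least two. We also extend the Yang--Baxter operators of the quantum alcove model to differential forms, which gives a Chevalley formula for an arbitrary weight.
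\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the geometric meaning of the second parameter of the \emph{Macdonald polynomials} $P_\lambda(q,t)$. At $t=0$, the relevant space is the \emph{semi-infinite flag manifold} $\QQ=\QQ_G$ of a simply-connected simple group $G$ over $\bC$. The cohomology of the line bundle $\CO(\lambda)$ on $\QQ$ has character $P_\lambda(q,0)/\prod_i(q;q)_{\lambda_i}$ if $\lambda=\sum_i\lambda_i\varpi_i$ is dominant, and it vanishes otherwise \cite{BF2,KNS}. Lenart, Naito, and Sagaki \cite{LNS} described the tensor product with $\CO(\lambda)$, for any weight, as an ordered product of \emph{Yang--Baxter operators} along an alcove path, times a scalar to which only the simple roots contribute. We show that both descriptions persist for general $t$, once functions are replaced by differential forms.

Since $\QQ$ is singular and of infinite type, one must first say what a differential form on it is. In 2012, Braverman, Finkelberg, and Shiraishi \cite{BFS} proposed to start with the sheaf $\Omega^p$ on the open $G[\![z]\!]$-orbit, and to take its \emph{minimal extension} $\fj_{!*}\Omega^p$ as a perverse coherent sheaf \cite{AB}. They conjectured \cite[Conjecture~1.8]{BFS} that
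\[
\chi_t(\lambda):=\sum_{p\ge0}(-t)^p\,\chi\bigl(\QQ,\ \fj_{!*}\Omega^p\otimes\CO(\lambda)\bigr)
\]
vanishes for non-dominant $\lambda$, and is an explicit multiple of $P_\lambda(q,t)$ for dominant $\lambda$. Their treatment of $SL_n$ rests on Laumon's small resolution of the space of quasi-maps, which has no analogue in general.

Our first result is that $\fj_{!*}\Omega^p$ is the $p$-th \emph{Du Bois complex} of $\QQ$, for every $G$ (Theorem~\ref{thm:ic}). Based on it, we prove that all the cohomology groups above vanish if $\lambda$ is not dominant, and that
\begin{equation}\label{eq:main}
\chi_t(\lambda)=\prod_{i\in I}\frac{(t;q)_{\lambda_i}}{(1-t)\,(q;q)_{\lambda_i}}\cdot P_\lambda(q,t)
\end{equation}
if $\lambda$ is dominant (Theorem~\ref{thm:euler}). This settles the conjecture. Its vanishing assertion holds, and so does the proportionality to $P_\lambda(q,t)$. However, the conjectured scalar has a factor for each positive root, and the factors for the non-simple roots must be deleted (Corollary~\ref{cor:scalar}). The correction is needed even for $SL_3$, where it can be seen by a direct computation (Example~\ref{exa:sl3}); the theorems of \cite{BFS} about Laumon spaces are not affected.

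The proof of Theorem~\ref{thm:ic} has two parts. We show that the local cohomology of a Du Bois complex depends only on a formal neighborhood, without any Noetherian hypothesis (Proposition~\ref{prop:excision}). This transfers the problem to the finite-dimensional \emph{zastava spaces}. On these, we use the symplectic structure of \cite{FKMM} to prove a Lefschetz theorem for logarithmic forms (Proposition~\ref{prop:HL}), which takes the place of a small resolution. It is a local counterpart of the curious Lefschetz property of cluster varieties \cite{LS}.

Finally, we carry the method of \cite{LNS} over to differential forms. Deforming its Yang--Baxter operators, we compute the contribution of each semi-infinite Schubert cell to $\chi_t$, and we obtain a Chevalley formula for an arbitrary weight (Theorem~\ref{thm:chev}). The contributions add up to the Ram--Yip formula \cite{RY}. Thus, for strictly dominant weights, \eqref{eq:main} has two proofs, one by orthogonality and one by alcove paths. For finite-dimensional flag manifolds, the corresponding Chevalley formula is that of Mihalcea, Naruse, and Su \cite{MNS}. We should also mention the algebraic categorification of Macdonald polynomials in \cite{KKM}, which uses modules over Lie superalgebras.

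\section{Background on semi-infinite flag manifolds and zastava spaces}

\subsection{Root systems and Macdonald polynomials}
Let $B=TN$ and $B^-=TN^-$ be opposite Borel subgroups of $G$. We denote by $W$ the Weyl group, by $\Phi=\Phi^+\sqcup\Phi^-$ the roots, and by $\alpha_i$ and $\varpi_i$, $i\in I$, the simple roots and fundamental weights. Let $P$ and $Q^\vee$ be the weight and coroot lattices, and let $Q^+$ and $Q^{\vee,+}$ be the monoids spanned by the simple roots and coroots. For $\beta=\sum_i\beta_i\alpha_i^\vee$, we set $|\beta|:=\sum_i\beta_i$. We write $(a;q)_\infty:=\prod_{k\ge0}(1-q^ka)$ and $(a;q)_n:=(a;q)_\infty/(q^na;q)_\infty$ for $n\in\bZ$.

For $\mu$ dominant, let $m_\mu:=\sum_{\nu\in W\mu}\be^\nu$. The Macdonald polynomial $P_\lambda(q,t)$ is the unique element of the form $m_\lambda+\sum_{\mu<\lambda}c_\mu m_\mu$ such that
\begin{equation}\label{eq:orth}
\CT\bigl(P_\lambda\,\overline{m_\mu}\,\Delta\bigr)=0\quad\text{for }\mu<\lambda,\qquad
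\Delta:=\prod_{\gamma\in\Phi}\frac{(\be^\gamma;q)_\infty}{(t\be^\gamma;q)_\infty};
\end{equation}
here $\overline{\be^\nu}=\be^{-\nu}$, and $\CT$ is the coefficient of $\be^0$; see \cite{Mac}.

\subsection{The semi-infinite flag manifold}
Let $V_i$ be the fundamental representation with highest weight vector $v_i$, and let $\overline{G/N}\subset\prod_iV_i$ be the multicone over $G/B$. The scheme $\QQ\subset\prod_i\bP(V_i[\![z]\!])$ consists of the tuples $u=(u_i)$ of nonzero power series, each taken up to a constant, which satisfy the equations of $\overline{G/N}$. (None of our results depends on nilpotents in this scheme structure.) It carries the line bundles $\CO(\lambda)=\boxtimes_i\CO(\lambda_i)$ and an action of $\bT:=T\times\bC^*$. We normalize characters so that the coordinate dual to $z^kv$, where $v$ has weight $\nu$, has character $q^k\be^\nu$.

The $G[\![z]\!]$-orbits are $\QQ^\beta:=\{\ord u_i=\beta_i\text{ for all }i\}$, $\beta\in Q^{\vee,+}$. The open orbit $\QQ^0$ is a limit of smooth varieties, and $\QQ_{\le n}:=\bigcup_{|\beta|\le n}\QQ^\beta$ is open and quasi-compact. Let $f_i(z)$ and $g_i(z)$ be the coordinates of $u_i$ of weights $\varpi_i$ and $\varpi_i-\alpha_i$. Let $\bU_\beta$ be the affine open set on which the coefficient of $z^{\beta_i}$ in $f_i$ is nonzero for all $i$, and let $\bF^\beta\subset\bU_\beta$ be defined by the vanishing of the $|\beta|$ lower coefficients. Then $\QQ^\beta\cap\bU_\beta$ is closed in $\bF^\beta$, and the $G$-translates of $\bU_\beta$ cover $\QQ^\beta$.

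\subsection{Zastava spaces}
The zastava space $Z^\beta$ is the affine scheme of tuples of polynomials $u_i=z^{\beta_i}v_i+(\text{lower terms})$ satisfying the equations of $\overline{G/N}$. The open set $\oZ^\beta$ where no $u_i$ has a zero is the space of maps $\bP^1\to G/B$ of degree $\beta$ sending $\infty$ to $eB$. Let $\bA^\beta\cong\bA^{|\beta|}$ be the space of tuples of monic polynomials of degrees $\beta_i$, viewed as configurations of colored points, and set
\[
\pi:Z^\beta\to\bA^\beta,\qquad u\mapsto(f_i).
\]
The groups $B$ and $\bT$ act on $Z^\beta$, as do the translations of $z$. The torus $T$ contracts $Z^\beta$ onto the \emph{zero section} $\{u_i=f_iv_i\}$ of $\pi$. We say that the coefficients of $z^{\beta_i-k}$ in $u_i$ have \emph{degree} $k$; their characters lie in $q^{-k}\be^{-Q^+}$. This grading makes $Z^\beta$ a cone, whose vertex is denoted by $0$.

\begin{prop}[\cite{FM,BFG,FKMM}; see also \cite{BF1,BDF}]\label{prop:zastava}
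The reduced variety $Z^\beta$ is irreducible of dimension $2|\beta|$. It is smooth along $\oZ^\beta$, and it is an affine space if $\beta$ is a multiple of a simple coroot. Moreover, the following hold.
\begin{enumerate}
\item Multiplication by monic polynomials gives finite maps $Z^{\beta'}\times\bA^{\beta-\beta'}\to Z^\beta$, for $0\le\beta'\le\beta$. They map the sets $\oZ^{\beta'}\times\bA^{\beta-\beta'}$ bijectively onto the strata of a stratification.
\item The complement of $\oZ^\beta$ is the zero set of a regular function $F$.
\item There is a symplectic form $\omega$ on $\oZ^\beta$, invariant under $B$ and under translations. In terms of the roots $z_{i,r}$ of $f_i$, and for some constants $c_i\neq0$ and $c_{ij}$, it is given by
\begin{equation}\label{eq:omega}
\omega=\sum_{i,r}c_i\,dz_{i,r}\wedge d\log g_i(z_{i,r})+\sum_{i<j}c_{ij}\sum_{r,s}\frac{dz_{i,r}\wedge dz_{j,s}}{z_{i,r}-z_{j,s}}.
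\end{equation}
\item Over the pairs of disjoint configurations in $\bA^{\beta'}\times\bA^{\beta''}$, the pullback of $Z^{\beta'+\beta''}$ is isomorphic to $Z^{\beta'}\times Z^{\beta''}$. This isomorphism respects the action of $T$ and the open sets $\oZ$, and it satisfies $g_i/f_i=g_i'/f_i'+g_i''/f_i''$.
\end{enumerate}
\end{prop}

By \eqref{eq:omega}, the form $\omega$ has degree $1$. Under the isomorphism in (4), it becomes the sum of the two symplectic forms and of a regular $2$-form on the base. Indeed, the difference is a symmetric combination of the forms $dz'_{i,r}\wedge dz''_{j,s}/(z'_{i,r}-z''_{j,s})$, and symmetric regular forms descend to symmetric powers.

Let $\bN:=N^-[\![z]\!]\times(1+z\bC[\![z]\!])^I$ act on $\QQ$ by $(n,\tau)u=(\tau_i\,nu_i)$. The next lemma is the form of the Drinfeld--Grinberg--Kazhdan theorem \cite{Dr} that we need.

\begin{lem}\label{lem:model}
The action map $\bN\times Z^\beta\to\QQ$ identifies every infinitesimal neighborhood of $\bN\times\pi^{-1}(0)$ with the corresponding neighborhood of $\bF^\beta$. The set $\QQ^\beta\cap\bU_\beta$ corresponds to $\bN\times\{0\}$.
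\end{lem}

\begin{proof}
Let $u$ be an $R$-point of $\bU_\beta$ at which the equations of $\bF^\beta$ are nilpotent. By Weierstrass preparation, after removing a unique $\tau$ we may assume that $f_i$ is monic of degree $\beta_i$, with nilpotent lower coefficients. This does not change the ideal generated by these coefficients. Now $f_i$ is invertible in $R(\!(z)\!)$. The open set $\prod_if_i\ne0$ of $\overline{G/N}$ is $N^-\times T$, so $u_i=f_i\,nv_i$ for a unique $n\in N^-(R(\!(z)\!))$. Write uniquely $n=n_+n_-$, with $n_+\in N^-(R[\![z]\!])$, $n_-\in N^-(R[z^{-1}])$, and $n_-(\infty)=1$. Then $n_+^{-1}u_i=f_i\,n_-v_i$ is a power series whose top term is $z^{\beta_i}v_i$, so $n_+^{-1}u\in Z^\beta(R)$. Conversely, a point of $Z^\beta(R)$ with these $f_i$ has $n_+=1$, which gives uniqueness. The last assertion is clear.
\end{proof}

\section{Background on Du Bois complexes}

\subsection{Definitions}
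For a scheme $Y$ of finite type over $\bC$, let $\DB^p_Y$ be its $p$-th Du Bois complex \cite{DB}. It computes the cohomology of the sheafification of $\Omega^p$ in the h-topology \cite{HJ}. For an arbitrary $\bC$-algebra $A$, we define $\DB^p(A)$ as the colimit of $R\Gamma(\Spec A',\DB^p)$ over the finitely generated subalgebras $A'$. This is compatible with localization. Hence every $\bC$-scheme $Y$ has a complex $\DB^p_Y$, functorial in $Y$, with quasi-coherent cohomology in degrees $\ge0$. For a closed subset $Y'$, defined locally by finitely many equations, let $\DB^p_{Y,Y'}$ be the fiber of $\DB^p_Y\to\DB^p_{Y'}$.

The first two properties below follow from the finite type case by passing to the limit. For the third, see \cite[Sections~2 and~3]{BM}.
\begin{enumerate}
\item[(D1)] The complex $\DB^p_Y$ depends only on $Y_{\mathrm{red}}$ and satisfies the K\"unneth formula. The natural map $\Omega^p_A\to\DB^p(A)$ is an isomorphism if $A$ is a filtered colimit of smooth algebras.
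\item[(D2)] The functor $\DB^p$ satisfies h-descent. In particular, if $\varphi:\widetilde Y\to Y$ is proper, finitely presented, and bijective over $Y\setminus Y'$ on field-valued points, then $R\varphi_*\DB^p_{\widetilde Y,\varphi^{-1}Y'}=\DB^p_{Y,Y'}$.
\item[(D3)] Consider a functor from $A$-algebras to uniformly bounded below complexes, which commutes with filtered colimits and satisfies h-descent. If it vanishes on valuation rings, then it vanishes.
\end{enumerate}

\subsection{Logarithmic complexes and weights}
Let $Y$ be an affine variety of dimension $d$, with a smooth dense open set $Y^\circ$. Choose a resolution $\varrho:\widetilde Y\to Y$ which is an isomorphism over $Y^\circ$, such that the complement $D$ of $Y^\circ$ is a simple normal crossing divisor. The complexes
\[
\CA^p_*:=R\varrho_*\Omega^p(\log D),\qquad \CA^p_!:=R\varrho_*\Omega^p(\log D)(-D)=\DB^p_{Y,Y\setminus Y^\circ}
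\]
do not depend on $\varrho$. We write $\epsilon$ for either of the symbols $*$ and $!$. By Grothendieck duality, the local cohomology $H^i_0(Y,\CA^p_*)$ at a point $0$ is Matlis dual to $H^{d-i}(Y,\CA^{d-p}_!)$, and the same holds with $*$ and $!$ exchanged. For the vertex of a cone, this is a duality of graded vector spaces. If $Y^\circ$ is affine, then
\begin{equation}\label{eq:saito}
H^i(Y,\CA^p_\epsilon)=0\ \text{ for }i+p>d,\qquad H^i_0(Y,\CA^p_\epsilon)=0\ \text{ for }i+p<d.
\end{equation}
Indeed, both extensions of $\mathbb{Q}_{Y^\circ}[d]$ to $Y$ are then mixed Hodge modules, and the $\CA^p_\epsilon[d-p]$ are the graded pieces of their de Rham complexes \cite{Sa}. This gives the first vanishing, and the second is its dual.

\begin{lem}\label{lem:weights}
Let a torus act on $Y=\Spec A$, and assume that the weights of $A$ lie in a strictly convex rational polyhedral cone $\sigma$.
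\begin{enumerate}
\item The weights of the cohomology of $\DB^p(A)$ lie in $\sigma$, and its weight zero part is $\DB^p(A_0)$.
\item Let $Y$ be a variety with $A_0=\bC$, and let $0$ be its fixed point. For invariant $Y^\circ$, the weights of $H^\bullet(Y,\CA^p_*)$ lie in $\sigma$; if $0\notin Y^\circ$, those of $H^\bullet(Y,\CA^p_!)$ lie in $\sigma\setminus\{0\}$.
\item If $Y$ is of finite type and $A_0=\bC$, then the weights of $H^\bullet_0(Y,\DB^p)$ lie in $-\sigma$ and have finite multiplicities.
\end{enumerate}
\end{lem}

\begin{proof}
The action of a cocharacter which is non-negative on $\sigma$ extends to a morphism $\bA^1\times Y\to Y$. By functoriality and the K\"unneth formula, its action on cohomology extends to $\bA^1$ as well. If the cocharacter is positive on $\sigma\setminus\{0\}$, then $0\in\bA^1$ acts through the retraction onto $\Spec A_0$. This proves (1), and hence the assertion about $\CA^p_!$. The same argument, applied to the open set $\bC^*\times Y^\circ$ of $\bA^1\times Y$, treats $\CA^p_*$. For (3), stratify $Y$ by smooth invariant subvarieties, and apply duality and (2) to the complex $\CA^p_!$ of each stratum.
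\end{proof}

\subsection{Additional results}
The maps provided by Lemma~\ref{lem:model} are maps of non-Noetherian rings, and we have no flatness statement for them. The following result does not require one. The idea of testing excision on valuation rings is taken from \cite{BM}.

\begin{prop}\label{prop:excision}
Let $A\to B$ be a map of $\bC$-algebras, and let $\fa\subset A$ be a finitely generated ideal such that $A/\fa^n\cong B/\fa^nB$ for all $n$. Then $R\Gamma_\fa\DB^p(A)\to R\Gamma_\fa\DB^p(B)$ is an isomorphism.
\end{prop}

\begin{proof}
We treat two special cases first, in which $\fa=(a)$.

(a) Assume that $A$ and $B$ are valuation rings in which $a\ne0$. By Zariski's local uniformization, both are filtered colimits of smooth algebras. So $\DB^p=\Omega^p$ for both, this module is flat, and the cotangent complex over $\bC$ is $\Omega^1$. Since $B\otimes^L_AA/a=A/a$, we have $\mathbb{L}_{B/A}\otimes^L_BB/a=0$. Therefore $\Omega^p_A/a\cong\Omega^p_B/a$, which gives the claim.

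(b) Assume that $B=A/J$, where $aJ=J$. By (D3), applied to the functor
\begin{equation}\label{eq:functor}
A'\mapsto R\Gamma_\fa\Cone\bigl(\DB^p(A')\to\DB^p(A'\otimes_AB)\bigr),
\end{equation}
we may assume that $A$ is a valuation ring. We may also assume that $a$ is neither zero nor a unit. Then no power of $a$ lies in $J$, since $J\subset a^nA$ for all $n$. Hence $\sqrt J$ is a prime ideal contained in every $a^nA$, and (a) applies to $A\to A/\sqrt J$.

In the general case, \eqref{eq:functor} again reduces us to a valuation ring $A$ and $\fa=(a)$, where $a$ is neither zero nor a unit. The completion $\widehat A$ is a valuation ring in which $a\neq0$. So the kernel $J=\bigcap_na^nB$ of $B\to\widehat A$ satisfies $aJ=J$, and by (b) we may assume that $B\subset\widehat A$. We may also invert $1+aB$, as this does not change local cohomology. Given $0\ne b\in B$, choose $n$ with $b\notin a^nB$, and write $b=c+a^{n+1}b'$ with $c\in A$. Then $c$ divides $a^n$, so $b\in c(1+aB)$. Thus $B$ is a valuation ring, and (a) applies.
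\end{proof}

\section{Differential forms on semi-infinite flag manifolds}

The perversity used in \cite{BFS} assigns $|\beta|$ to the orbit $\QQ^\beta$. The minimal extension of \cite[Section~4]{AB} is then characterized as follows.

\begin{dfn}\label{dfn:ic}
The complex $\fj_{!*}\Omega^p$ is the extension $K$ of $\Omega^p_{\QQ^0}$ to $\QQ$ such that, for all $\beta\ne0$,
\begin{enumerate}
\item[(S)] the stalks of $\CH^i(K)$ along $\QQ^\beta$ vanish for $i\ge|\beta|$;
\item[(C)] the local cohomology sheaves $\CH^i_{\QQ^\beta}(K)$ vanish for $i\le|\beta|$.
\end{enumerate}
\end{dfn}

These conditions determine $K$: its restriction to $\QQ_{\le n}$ is the truncation $\tau_{<n}$ of the derived direct image of its restriction to $\QQ_{\le n-1}$. We now state our main results.

\begin{thm}\label{thm:ic}
For every $G$ and every $p\ge0$, we have $\fj_{!*}\Omega^p\cong\DB^p_{\QQ}$.
\end{thm}

\begin{thm}\label{thm:euler}
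Let $\lambda\in P$, and set $H^{p,i}_\lambda:=H^i(\QQ,\ \fj_{!*}\Omega^p\otimes\CO(\lambda))$.
\begin{enumerate}
\item If $\lambda$ is not dominant, then $H^{p,i}_\lambda=0$ for all $p$ and $i$.
\item If $\lambda$ is dominant, then for each $p$ the space $\bigoplus_iH^{p,i}_\lambda$ is finite-dimensional in each $q$-degree, and
\[
\sum_{p,i}(-1)^{p+i}t^p\ch H^{p,i}_\lambda=\prod_{i\in I}\frac{(t;q)_{\lambda_i}}{(1-t)\,(q;q)_{\lambda_i}}\cdot P_\lambda(q,t).
\]
\end{enumerate}
\end{thm}

The scalar predicted by \cite[Conjecture~1.8(b)]{BFS} is
\begin{equation}\label{eq:bfs}
H_0\prod_{\gamma\in\Phi^+}\frac{(t^{|\gamma^\vee|};q)_{\langle\lambda,\gamma^\vee\rangle}}{(qt^{|\gamma^\vee|-1};q)_{\langle\lambda,\gamma^\vee\rangle}}
\prod_{\gamma\in\Phi^+,\ |\gamma^\vee|>1}\frac{(t^{|\gamma^\vee|-1};q)_\infty}{(qt^{|\gamma^\vee|};q)_\infty},
\end{equation}
where $H_0$ does not depend on $\lambda$.

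\begin{cor}\label{cor:scalar}
If $|I|\ge2$, then no choice of $H_0$ makes \eqref{eq:bfs} the correct scalar for both $\lambda=0$ and $\lambda=\sum_i\varpi_i$.
\end{cor}

\begin{proof}
Up to a factor independent of $\lambda$, the ratio of \eqref{eq:bfs} to the scalar in Theorem~\ref{thm:euler} is the part of the first product indexed by the non-simple roots. It equals $1$ for $\lambda=0$, and $1+(|I|-1)(q+q^2)t+O(t^2)$ for $\lambda=\sum_i\varpi_i$.
\end{proof}

\begin{exa}\label{exa:sl3}
Let $G=SL_3$ and $\lambda=0$. We compute the coefficient of $t$ without using the theorems. The scheme $\QQ$ is cut out of a product of two infinite projective spaces by the coefficients of the pairing $\langle u_1,u_2\rangle$, and $Z^\beta$ is a complete intersection. By Lemma~\ref{lem:model}, the sheaf $\CO_{\QQ}$ has depth $2|\beta|$ along $\QQ^\beta$. The conormal sequence is a locally free resolution of $\Omega^1_{\QQ}$ of length one, so $\Omega^1_{\QQ}$ has depth at least $2|\beta|-1$ along $\QQ^\beta$. It is locally free where $|\beta|=1$. Hence $\fj_{!*}\Omega^1=\Omega^1_{\QQ}$.

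The line bundles $\CO(-\varpi_1)$, $\CO(-\varpi_2)$, and $\CO(-\varpi_1-\varpi_2)$ have no cohomology \cite{BF2}. The conormal and Euler sequences therefore give $\chi(\Omega^1_{\QQ})=-2$, so that $\chi_t(0)=1+2t+O(t^2)$. This agrees with \eqref{eq:main}. By \cite[Theorem~1.6]{BFS}, we have $H_0=(1-t)^{-3}(1-t^2)^{-1}$, and so the coefficient of $t$ in \eqref{eq:bfs} is $3-(1-q)^{-1}$ instead.
\end{exa}

\begin{rema}
(1) The conjecture is announced in \cite{BFS} as proved for $SL_n$, by means of Laumon's resolution. Example~\ref{exa:sl3} shows that this resolution does not compute $\fj_{!*}$ on the space of arcs. We offer a heuristic explanation, which is not used below. For $\beta=\alpha_1^\vee+\alpha_2^\vee$, the space $Z^\beta$ is a line times a three-dimensional quadric cone. The small resolution contributes the functions on this line in cohomological degree $1$. On $\QQ$ a defect cannot move away from $z=0$, so this contribution is replaced by its local cohomology. The latter lies in degree $2=|\beta|$, which (S) forbids.

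(2) For non-simply-laced groups, a modified construction is proposed in \cite{BFS}. We do not consider it here; by Theorem~\ref{thm:euler}, the unmodified one already gives Macdonald polynomials.
\end{rema}

\section{Proof of Theorem~\ref{thm:ic}}

\subsection{A Lefschetz theorem on zastava spaces}\label{sec:HL}
Let $\beta\ne0$ and $n:=|\beta|$, and let $Z$ be the reduced variety $Z^\beta$. Choose $k\in I$ with $\beta_k>0$, and let $a$ be the average of the roots of $f_k$. Translations give a decomposition $Z=\bA^1\times Z'$, where $Z':=\{a=0\}$ has dimension $2n-1$. The logarithmic complexes on $Z$ and $Z'$ are taken with respect to $\oZ$ and $\oZ':=\oZ\cap Z'$, which are affine by Proposition~\ref{prop:zastava}(2). We fix a $\bT$-equivariant resolution $(\widetilde Z',D)$ of $Z'$, and we use its product with $\bA^1$ for $Z$.

By translation invariance, we can write
\[
\omega=da\wedge\eta+\omega',
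\]
where $\eta$ and $\omega'$ are forms on $\oZ'$ of degrees $0$ and $1$. By \eqref{eq:omega}, some vector field $h\in\operatorname{Lie}T$ satisfies $\iota_h\omega=-da$; that is, $\iota_h\eta=1$ and $\iota_h\omega'=0$.

Suppose that $\eta$ and $\omega'$ have logarithmic poles along $D$. Then $\Omega^p_{\widetilde Z'}(\log D)=\CR^p\oplus(\eta\wedge\CR^{p-1})$, where $\CR^p$ is the kernel of $\iota_h$. Let $\CR^p_*$ and $\CR^p_!$ be the derived direct images of $\CR^p$ and $\CR^p(-D)$ on $Z'$. Each $\CR^p_\epsilon$ is a summand of both $\CA^p_\epsilon$ and $\CA^{p+1}_\epsilon$, so \eqref{eq:saito} gives
\begin{equation}\label{eq:R}
H^i(Z',\CR^p_\epsilon)=0\ \text{ for }i>2n-2-p,\qquad H^i_0(Z',\CR^p_\epsilon)=0\ \text{ for }i<2n-1-p.
\end{equation}

\begin{prop}\label{prop:HL}
The form $\omega$ has logarithmic poles. For all $l\ge1$ and both values of $\epsilon$, the maps
\[
\omega^l:\CA^{n-l}_\epsilon\to\CA^{n+l}_\epsilon\ \text{ on }Z,\qquad
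(\omega')^l:\CR^{n-1-l}_\epsilon\to\CR^{n-1+l}_\epsilon\ \text{ on }Z'
\]
are isomorphisms.
\end{prop}

\begin{proof}
A Lefschetz property of this kind amounts to an action of $\mathfrak{sl}_2$ on cohomology, so it is preserved by tensor products. The complex $\CA^\bullet_\epsilon$ on $Z$ is $\CO_{\bA^1}\otimes\Lambda[da,\eta]\otimes\CR^\bullet_\epsilon$, and $da\wedge\CR^\bullet_\epsilon$ gives a summand on which $\omega$ acts as $\omega'$. Hence the two assertions are equivalent, over any open set of $Z'$ above which $\omega$ is logarithmic.

We use induction on $n$. Let $\Sigma\subset Z$ be the closed set of points near which $\omega$ fails to be logarithmic or fails to have the Lefschetz property. It is stable under $B$ and translations, and it does not meet $\oZ$.

\emph{Step 1. Every configuration in $\pi(\Sigma)$ is concentrated at one point.} Consider a configuration supported at $m\ge2$ points, with multiplicities $\beta^{(1)},\ldots,\beta^{(m)}$. As $\Sigma$ is closed and $T$-stable, it suffices to treat the point of the zero section above it. By Proposition~\ref{prop:zastava}(4) and translation, this point is \'etale locally the vertex of $\prod_bZ^{\beta^{(b)}}$. There $\omega=\sum_b\omega_b+\kappa$, with $\kappa$ a regular $2$-form on the base. By induction, $\omega$ is logarithmic and $\sum_b\omega_b$ has the Lefschetz property.

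Let $\theta_s$ be the dilation of this product by $s\in\bC^*$. The $\omega_b$ have degree $1$, while all Taylor components of $\kappa$ have degree at least $2$. So the family $s^{-1}\theta_s^*\omega$ extends to $s=0$, with value $\sum_b\omega_b$. For a map of coherent complexes, being an isomorphism is an open condition. Therefore $s^{-1}\theta_s^*\omega$ has the Lefschetz property at the vertex for some $s\ne0$, and hence so does $\omega$.

\emph{Step 2. We have $\Sigma\cap Z'\subset\{0\}$.} Let $u\in\Sigma$, with $\pi(u)$ concentrated at $z_0$. Since $u\notin\oZ$, some $u_i$ vanishes at $z_0$, and this remains true for all $N$-translates of $u$. Suppose that the map $\bP^1\to G/B$ underlying $u$ is not constant. A general $N$-translate of it sends $z_0$ into the affine cell $N^-B/B$, and it must leave this cell at some other point of $\bA^1$. The corresponding configuration has at least two points, contrary to Step~1. So the map is constant, and $u_i=(z-z_0)^{\beta_i}v_i$.

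\emph{Step 3. The vertex.} By Lemma~\ref{lem:weights} and duality, the groups $H^\bullet(Z',\CA^p_*)$ live in degrees $\ge0$, and the groups $H^\bullet_0(Z',\CA^p_*)$ in degrees $<0$. By Step~2, $\eta$ and $\omega'$ are sections of $\CA^1_*$ and $\CA^2_*$ over $Z'\setminus\{0\}$. The obstructions to extending them lie in $H^1_0$ and have degrees $0$ and $1$, so they vanish. Thus $\omega$ is logarithmic.

Let $C$ be the cone of $(\omega')^l:\CR^{n-1-l}_*\to\CR^{n-1+l}_*$, where we raise the degrees on the source by $l$. It is supported at $0$, so $H^\bullet(Z',C)=H^\bullet_0(Z',C)$. The left side lives in degrees $\ge0$ and the right side in degrees $<l$. In a degree belonging to $[0,l)$, the source has no global cohomology and the target has no local cohomology. In such a degree, we therefore have
\[
H^i(Z',\CR^{n-1+l}_*)=H^i(Z',C)=H^{i+1}_0(Z',\CR^{n-1-l}_*).
\]
By \eqref{eq:R}, the first group vanishes for $i>n-1-l$, and the last one for $i<n-1+l$. Hence $C=0$. The proof for $\epsilon={!}$ is the same, with the interval $(0,l]$.
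\end{proof}

Combining Proposition~\ref{prop:HL} with \eqref{eq:R}, we obtain
\begin{equation}\label{eq:min}
H^i(Z',\CR^p_\epsilon)=0\qquad\text{for }i>\min(p,\,2n-2-p).
\end{equation}
In particular, $\CA^p_\epsilon$ has no cohomology in cohomological degrees $\ge n$. Condition (S) requires one more degree.

\subsection{The top cohomology}

\begin{prop}\label{prop:top}
If $\beta$ is not a multiple of a simple coroot, then $H^{n-1}(Z,\CA^p_!)=0$ for all $p$.
\end{prop}

\begin{proof}
Choose $j$ with $m:=\langle\alpha_j,\beta\rangle>0$, which is possible since the Cartan matrix is positive definite after symmetrization. By assumption, we can take $k\neq j$ in Section~\ref{sec:HL}.

We claim that $\oZ'\cong\bA^1\times Y$, with $Y$ smooth and affine. The root subgroup $N_j\cong\bA^1$ of $\alpha_j$ does not change $f_k$, so it preserves $\oZ'$. For a map in $\oZ'$, the pullback of $G\to G/B$ is a $B$-bundle on $\bP^1$, trivialized at $\infty$. The quotient $\bC^*\ltimes N_j$ of $B$ turns it into an $\CO(-m)$-torsor trivialized at $\infty$. Taking its class defines a morphism
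\[
\oZ'\to H^1\bigl(\bP^1,\CO(-m)(-\infty)\bigr).
\]
The group $N_j$ changes only the trivialization. So it acts on the target by translations, through the connecting map from $H^0(\CO(-m)|_\infty)$, which is injective as $m>0$. Composing with a linear form, we obtain an equivariant map $\oZ'\to N_j$. Its fiber is the required $Y$.

The function $F$ is a unit on $\oZ'$. Hence it is homogeneous and is pulled back from $Y$; its degree is positive since $F(0)=0$. Set $\zeta:=d\log F$. For any constant $c$, the connection $\nabla:=d-c\,\zeta$ is pulled back from an affine variety of dimension $2n-2$, so
\begin{equation}\label{eq:dR}
H^{2n-1}_{\mathrm{dR}}(\oZ',\nabla)=0.
\end{equation}

Set $E^{p,i}:=H^i(\widetilde Z',\Omega^p(\log D)(-D))$. By \eqref{eq:min}, we have $E^{p,i}=0$ for $i\ge n$. Moreover, $E^{p,n-1}=0$ unless $p\in\{n-1,n\}$, and these two groups are isomorphic. They live in positive degrees, by Lemma~\ref{lem:weights}. We fix a degree $e>0$, and we set $c:=e/\deg F>0$.

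The composite of $\zeta\wedge$ and $d$ raises $p$ by $2$, so it vanishes on $E^{\bullet,n-1}$. Take its commutator with contraction by the Euler vector field of the grading. By Cartan's formula, we find that $e\,\zeta\wedge{}=(\deg F)\,d$ in degree $e$. Thus $\nabla$ vanishes on the part of $E^{\bullet,n-1}$ of degree $e$.

Now consider the spectral sequence, with first page $E^{p,i}$, of the complex $(\Omega^\bullet(\log D)(-D),\nabla)$. In degree $e$, we have just seen that no differential enters $E^{n,n-1}$. None leaves it, by \eqref{eq:saito}. The residue of $\nabla$ on $\CO(-D)$ along a component $D_b$ is $1-c\,\ord_{D_b}F<1$. As no residue is a positive integer, the complex computes $H^\bullet_{\mathrm{dR}}(\oZ',\nabla)$; see \cite[Section~2]{EV}. So \eqref{eq:dR} shows that $E^{n,n-1}$ vanishes in degree $e$, for every $e$. The assertion for $Z=\bA^1\times Z'$ follows.
\end{proof}

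\subsection{The Du Bois complex of a zastava space}

\begin{prop}\label{prop:Z}
Let $\beta\neq0$ and $n=|\beta|$.
\begin{enumerate}
\item We have $H^i_0(Z^\beta,\DB^p)=0$ for $i\le n$.
\item We have $H^i_{\pi^{-1}(0)}(Z^\beta,\DB^p)=0$ for $i>n$, and $\Omega^p\to\DB^p$ induces a surjection on $H^n_{\pi^{-1}(0)}$.
\item Every character $q^e\be^\nu$ occurring in $H^\bullet_0(Z^\beta,\DB^p)$ satisfies $\nu\in Q^+$ and $e\ge\max(n-p,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:zastava}(1) and (D2), the complex $\DB^p$ is an iterated extension of the direct images, under finite maps, of the complexes
\begin{equation}\label{eq:pieces}
\CA^{p'}_!(Z^{\beta'})\boxtimes\Omega^{p-p'}_{\bA^{\beta-\beta'}},\qquad0\le\beta'\le\beta.
\end{equation}

(1) Let $\beta'\ne0$. By \eqref{eq:min} for $\epsilon=*$ and duality, $H^i_0(Z^{\beta'},\CA^{p'}_!)=0$ for $i\le|\beta'|$. Hence \eqref{eq:pieces} has no $H^i_0$ for $i\le n$. Choose $j$ with $\beta_j>0$. The strata with $\beta'\in\bZ_{\ge0}\alpha_j^\vee$, which include $\beta'=0$, form a closed affine space of dimension $n+\beta_j$, with coordinates the $f_i$ and $g_j$. Its sheaves of forms have no $H^i_0$ for $i\le n$ either.

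(2) We first claim that $\CH^i(\DB^p)=0$ for $i>\max(n-2,0)$. This is clear if $\beta$ is a multiple of a simple coroot. Otherwise it holds for each complex \eqref{eq:pieces}: trivially for $\beta'=0$, by \eqref{eq:min} for $0<\beta'<\beta$, and by Proposition~\ref{prop:top} for $\beta'=\beta$.

Suppose that $\CH^i(\DB^p)$, with $i>0$, is nonzero above a configuration supported at $m$ points. By Proposition~\ref{prop:zastava}(4) and the claim,
\[
i\le\sum_{b=1}^m\max(|\beta^{(b)}|-2,\,0)\le n-m-1.
\]
So $\pi_*\CH^i(\DB^p)$ is supported in dimension less than $n-i$. The cokernel of $\pi_*\Omega^p\to\pi_*\CH^0(\DB^p)$ is supported in dimension less than $n$, since the reduced variety is smooth above configurations of $n$ distinct points. Local cohomology on $\bA^\beta$ vanishes above the dimension of the support, and (2) follows.

(3) It suffices to treat \eqref{eq:pieces}, whose local cohomology is dual to the cohomology of $\CA^{2|\beta'|-p'}_*\boxtimes\Omega^{|\beta-\beta'|-p+p'}$. Lemma~\ref{lem:weights} gives $\nu\in Q^+$ and $e\ge0$. By Proposition~\ref{prop:HL}, the cohomology of the first factor lives in degrees $\ge|\beta'|-p'$. That of the second factor lives in degrees $\ge|\beta-\beta'|-p+p'$. Hence $e\ge n-p$.
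\end{proof}

\subsection{Proof of Theorem~\ref{thm:ic}}
By (D1), $\DB^p_{\QQ}$ restricts to $\Omega^p$ on $\QQ^0$. Let $\beta\ne0$ and $n=|\beta|$. Using the action of $G$, it suffices to check (S) and (C) on $\bU_\beta$. By Lemma~\ref{lem:model} and Proposition~\ref{prop:excision},
\begin{equation}\label{eq:transfer}
R\Gamma_{\bF^\beta}(\bU_\beta,\DB^p)\cong\bigoplus_{p'}\Gamma(\bN,\Omega^{p-p'})\otimes R\Gamma_{\pi^{-1}(0)}(Z^\beta,\DB^{p'}).
\end{equation}
The same holds with the smaller supports $\QQ^\beta\cap\bU_\beta$ and $\{0\}$. So (C) follows from Proposition~\ref{prop:Z}(1).

By Proposition~\ref{prop:Z}(2), the complex \eqref{eq:transfer} lies in cohomological degrees $\le n$. The set $\bU_\beta\setminus\bF^\beta$ is stratified by its intersections with the $\bF^{\beta'}$, $\beta'<\beta$. The local cohomology along such a stratum is a localization of \eqref{eq:transfer} for $\beta'$, so it lies in degrees $<n$. Therefore $H^i(\bU_\beta,\DB^p)=0$ for $i>n$, and the second map in
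\[
H^n_{\bF^\beta}(\bU_\beta,\Omega^p)\longrightarrow H^n_{\bF^\beta}(\bU_\beta,\DB^p)\longrightarrow H^n(\bU_\beta,\DB^p)
\]
is surjective.

The first map is surjective as well. Indeed, the ideal $\fa$ of $\bF^\beta$ has $n$ generators $a_1,\ldots,a_n$, so $H^n_\fa(M)=\varinjlim_e M/(a_1^e,\ldots,a_n^e)M$. By Lemma~\ref{lem:model}, the $p$-forms on $\bU_\beta$ surject onto those on $\bN\times Z^\beta$ modulo any power of $\fa$. It remains to apply \eqref{eq:transfer} and Proposition~\ref{prop:Z}(2).

The composite of the two maps factors through $H^n(\bU_\beta,\Omega^p)$, which is zero because $\bU_\beta$ is affine. Hence $H^n(\bU_\beta,\DB^p)=0$, and (S) holds. \qed

\section{Proof of Theorem~\ref{thm:euler}}

We write $\DB^p(\lambda)$ for $\DB^p\otimes\CO(\lambda)$. On a $\bT$-scheme which is not quasi-compact, we compute cohomology weight by weight, as a derived limit over quasi-compact invariant open sets. For $\DB^p_{\QQ}(\lambda)$ this is the usual cohomology, since by (C) the group $H^i(\QQ_{\le n},\DB^p(\lambda))$ is independent of $n>i$.

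\subsection{Non-dominant weights}
Assume that $\lambda_j<0$. Let $\varphi:\bP^1\times\QQ\to\QQ$ be the morphism which multiplies $u_j$ by $c_0+c_1z$, for $[c_0:c_1]\in\bP^1$. It pulls $\CO(\lambda)$ back to $\CO(\lambda_j)\boxtimes\CO(\lambda)$, and it is the identity on $\{[1:0]\}\times\QQ$. So the identity of $H^\bullet(\QQ,\DB^\bullet(\lambda))$ factors through the restriction map
\[
H^\bullet(\bP^1,\Omega^\bullet(\lambda_j))\otimes H^\bullet(\QQ,\DB^\bullet(\lambda))\longrightarrow H^\bullet(\QQ,\DB^\bullet(\lambda)).
\]
This map is zero, as $H^0(\bP^1,\CO(\lambda_j))=0$. In view of Theorem~\ref{thm:ic}, this proves Theorem~\ref{thm:euler}(1).

\subsection{Semi-infinite Schubert cells}\label{sec:cells}
Let $\bI\subset G[\![z]\!]$ be the preimage of $B^-$. We write the elements of $\Waf=W\ltimes Q^\vee$ as $wz^\xi$. The $\bI$-orbits in $\QQ$ are the cells $C_y$ through the points $(z^{\beta_i}wv_i)_i$, for $y=wz^\beta$ with $\beta\in Q^{\vee,+}$; see \cite{KNS}. Let $Y\subset\QQ$ be a closed union of cells.

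Let $\bN_w\subset\bN$ be the subgroup defined by $n(0)\in w^{-1}N^-w$. It preserves $w^{-1}Y$, it acts simply transitively on $w^{-1}C_y$, and $\bN\cong\bN_w\times\bA^{\ell(w)}$. Lemma~\ref{lem:model} and Proposition~\ref{prop:excision} therefore give
\begin{equation}\label{eq:cell}
R\Gamma_{C_y}(Y,\DB^\bullet)\cong\Gamma(C_y,\Omega^\bullet)\otimes R\Gamma_0(S,\DB^\bullet).
\end{equation}
Here $S$ is a closed subset of $\bA^{\ell(w)}\times Z^\beta$, on which the action of $\bT$ is twisted by $w$; it is the whole space if $Y=\QQ$. In particular, the sheaves $\CH^i_{C_y}(\DB^p_Y)$ are free $\CO_{C_y}$-modules.

The coordinates on $C_y$ have characters $q^e\be^\nu$, with $\nu$ in a finite set, and with either $e>0$, or $e=0$ and $\nu\in\Phi^-$. The inverse characters of the coordinates on $S$ are of the same kind. By Lemma~\ref{lem:weights}(3), for each $p$ the cohomology of \eqref{eq:cell} has finite-dimensional weight spaces, and it involves only non-negative powers of $q$.

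Let $\mathbf{P}:=\prod_i\bP(\bC[\![z]\!]v_i)\subset\QQ$. The $T$-fixed locus of $\QQ$ is $\bigsqcup_{w\in W}w\mathbf{P}$.

\begin{prop}\label{prop:tri}
Let $\lambda\in P$ and $w\in W$. The $T$-weights of $H^\bullet(Y,\DB^p(\lambda))$ lie in $w(\lambda-Q^+)$, and the part of weight $w\lambda$ is $H^\bullet(Y\cap w\mathbf{P},\DB^p(\lambda))$.
\end{prop}

\begin{proof}
Let $\QQ^\circ$ be the open set where all $f_i$ are nonzero, and let $\QQ^\circ_m$ be the one where their orders are at most $m$. The complement of $w\QQ_m^\circ$ in the infinite affine space $C_y$ is defined by equations in finitely many coordinates. It is a union of contact loci of hypersurfaces in the smooth variety $G/N$, so its codimension tends to infinity with $m$. Hence a free $\CO_{C_y}$-module has the same cohomology on $C_y$ and on $C_y\cap w\QQ^\circ_m$, in a range of degrees which grows with $m$.

As $\QQ_{\le n}$ contains finitely many cells, $\DB^p_Y(\lambda)$ has the same cohomology on $\QQ_{\le n}$ and on $\QQ_{\le n}\cap w\QQ^\circ$. Letting $n\to\infty$, we may replace $Y$ by $Y\cap w\QQ^\circ$. The map $u\mapsto(f_i)$, translated by $w$, is an affine retraction of this set onto $Y\cap w\mathbf{P}$. Its sheaf of algebras has $T$-weights in $-wQ^+$, with weight zero part the structure sheaf of the target, and $\CO(\lambda)$ is pulled back from the target. We conclude by Lemma~\ref{lem:weights}(1).
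\end{proof}

Thus, for dominant $\lambda$, the $T$-weights lie in the convex hull $\conv(W\lambda)$. After the twist by $\CO(\lambda)$, the cell $C_{wz^\beta}$ contributes only powers $q^e$ with $e\ge\langle\lambda,\beta\rangle$. If $Y=\QQ$, we also have $e\ge|\beta|-p$, by Proposition~\ref{prop:Z}(3). Assume that $\lambda$ is strictly dominant, or that $\lambda$ is dominant and $Y=\QQ$. Then, for fixed $p$ and $e$, finitely many cells contribute, and the cohomology is finite-dimensional. So
\[
\chi_t(Y,\lambda):=\sum_{p,i}(-1)^{p+i}t^p\ch H^i(Y,\DB^p(\lambda))
\]
is a well-defined element of $\bZ[\![q,t]\!][P]$, and it is the sum of the contributions of the cells.

\subsection{Dominant weights}
Let $\lambda$ be dominant. By Theorem~\ref{thm:ic}, we have $\chi_t(\lambda)=\chi_t(\QQ,\lambda)$. This element is $W$-invariant, and Proposition~\ref{prop:tri} gives
\[
\chi_t(\lambda)=\chi_t(\mathbf{P},\lambda)\,m_\lambda+\sum_{\mu<\lambda}c_\mu m_\mu.
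\]
By the Euler sequence, the factor of $\chi_t(\mathbf{P},\lambda)$ indexed by $i$ is the coefficient of $X^{\lambda_i}$ in $(1-t)^{-1}(tX;q)_\infty/(X;q)_\infty$. The $q$-binomial theorem then yields
\begin{equation}\label{eq:lead}
\chi_t(\mathbf{P},\lambda)=\prod_{i\in I}\frac{(t;q)_{\lambda_i}}{(1-t)\,(q;q)_{\lambda_i}}.
\end{equation}

It remains to check \eqref{eq:orth}; we follow Macdonald's argument for Hall--Littlewood polynomials. Set
\[
J_\beta:=\sum_{p,i}(-1)^{p+i}t^p\ch H^i_0(Z^\beta,\DB^p),\qquad
\Pi:=\left(\frac{(qt;q)_\infty}{(q;q)_\infty}\right)^{|I|}\prod_{\gamma\in\Phi^+}\frac{(t\be^{-\gamma};q)_\infty}{(\be^{-\gamma};q)_\infty};
\]
the latter is the character of the forms on $\bN$. Adding up the contributions \eqref{eq:cell}, we obtain
\[
\chi_t(\lambda)=\sum_{\beta\in Q^{\vee,+}}q^{\langle\lambda,\beta\rangle}\sum_{w\in W}w\bigl(\be^\lambda\,\Pi\,J_\beta\bigr),
\]
where each coefficient of $q^et^p$ is a finite sum of rational functions on $T$. Hence
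\[
\CT\bigl(\chi_t(\lambda)\,\overline{m_\mu}\,\Delta\bigr)=|W|\sum_\beta q^{\langle\lambda,\beta\rangle}\CT\bigl(\be^\lambda J_\beta\,\Pi\Delta\,\overline{m_\mu}\bigr).
\]
The factors of $\Delta$ indexed by negative roots cancel in $\Pi\Delta$, so this series involves only weights in $Q^+$. The same is true of $J_\beta$, by Proposition~\ref{prop:Z}(3). Therefore the constant term vanishes unless some element of $W\mu$ lies in $\lambda+Q^+$, which is impossible for $\mu<\lambda$. Thus $\chi_t(\lambda)$ is the product of \eqref{eq:lead} and $P_\lambda(q,t)$. \qed

\section{Yang--Baxter operators and a Chevalley formula}

We now refine Theorem~\ref{thm:euler} cell by cell, following the method of \cite[Section~5]{LNS}. Multiplying the $u_i$ by powers of $z$, we obtain cells $C_x$ for all $x\in\Waf$, with closures $\QQ(x)$. For $\mu$ strictly dominant, we set
\[
\chi_x(\mu):=\chi_t(\QQ(x),\mu)-\chi_t(\QQ(x)\setminus C_x,\mu).
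\]
We assign to $z$ the weight $-\delta$, so that $q=\be^{-\delta}$ and $z^\xi(\nu)=\nu-\langle\nu,\xi\rangle\delta$. Let $I_{\mathrm{af}}:=I\sqcup\{0\}$ index the simple affine roots, and let $\ell(wz^\xi):=\ell(w)+2|\xi|$ be the semi-infinite length. We write $[\,\cdot\,]$ for the truth value of a statement.

\subsection{Main results}
For $\gamma\in\Phi^+$ and $k\in\bZ$, let $\SR_{\gamma,k}$ be the $\Waf\times\Waf$ matrix with diagonal entries $1$, whose other nonzero entries are
\begin{equation}\label{eq:Rdef}
\SR_{\gamma,k}(x,xs_b):=(1-t)\,t^{(\ell(xs_b)-\ell(x)-1)/2}\,\be^{k\,xb}\qquad\text{for }b\in\gamma+\bZ\delta\text{ with }xb>0.
\end{equation}
It is unitriangular with respect to $\ell$. At $t=0$, only the edges of the quantum Bruhat graph survive in \eqref{eq:Rdef}, and we recover the quantum Bruhat operators of \cite{LNS}, up to weight factors.

These matrices commute with the right translations $X^\xi:x\mapsto xz^\xi$. So they can be viewed as $W\times W$ matrices over power series in the $X_i:=X^{\alpha_i^\vee}$, with off-diagonal entries
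\begin{equation}\label{eq:Rfin}
\SR_{\gamma,k}(w,ws_\gamma)=(1-t)\,t^{(\ell(ws_\gamma)-\ell(w)-1)/2}\,\be^{k\,w\gamma}\,\frac{E^{[w\gamma<0]}}{1-E},\qquad E:=q^{-k}t^{|\gamma^\vee|}X^{\gamma^\vee}.
\end{equation}

Let $A_\circ$ be the fundamental alcove for the hyperplanes $H_{\gamma,k}:=\{\langle\,\cdot\,,\gamma^\vee\rangle=k\}$. For an alcove path $\Gamma$, let $\SR_\Gamma$ be the product, from left to right, of the $\SR_{\gamma,k}^{\pm1}$ over the hyperplanes that it crosses. The sign is $+$ if the crossing is in the direction of $\gamma$.

The matrix $\SR_\Gamma$ depends only on the ends of $\Gamma$. Indeed, consider the hyperplanes containing a face of codimension $2$, and let $\nu$ be a rational point of this face. Conjugation by the diagonal matrix $(t^{\ell(w)/2}\be^{-w\nu})_w$ turns the corresponding matrices \eqref{eq:Rfin} into the operators of \cite[Section~3]{BFP}, for the multiplicative function $E$ of $\gamma^\vee$. It is proved there that these satisfy the Yang--Baxter equation. Any two paths with the same ends are related by moves across such faces and by cancelling steps back and forth.

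\begin{thm}\label{thm:chev}\mbox{}
\begin{enumerate}
\item Let $\mu$ be strictly dominant, and let $\Gamma$ be an alcove path from $A_\circ$ to $\mu-A_\circ$. Then
\[
\chi_x(\mu)=\kappa_\mu\sum_{y\in\Waf}\SR_\Gamma(x,y)\,\be^{y\mu},\qquad
\kappa_\mu:=\prod_{i\in I}\frac{(qt;q)_{\mu_i-1}}{(q;q)_{\mu_i-1}}.
\]
\item Let $\lambda$ be an arbitrary weight, and let $\Gamma$ be an alcove path from $A_\circ$ to $A_\circ+\lambda$. Define $b_\xi$ by $\sum_\xi b_\xi X^\xi=\prod_i(tX_i;q)_{\lambda_i}/(X_i;q)_{\lambda_i}$. Then, for all sufficiently dominant $\mu$,
\[
\chi_x(\lambda+\mu)=\sum_{y\in\Waf}\ \sum_{\xi\in Q^{\vee,+}}\SR_\Gamma(x,y)\,\be^{y\lambda}\,b_\xi\,\chi_{yz^\xi}(\mu).
\]
\end{enumerate}
\end{thm}

Part (2) is a Chevalley formula in the sense of \cite{KNS}, where classes are compared through their Euler characteristics after sufficiently dominant twists. The series $\sum_\xi b_\xi X^\xi$ replaces the sum over tuples of partitions in \cite{LNS}.

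\begin{exa}
Let $G=SL_2$ and $\mu=2\varpi=\alpha$. The shortest path crosses only $H_{\alpha,1}$, and (1) gives
\[
\chi_e(\mu)=\frac{(1-qt)\be^{\alpha}+1-t}{1-q},\qquad
\chi_s(\mu)=\frac{(1-qt)\be^{-\alpha}+q(1-t)}{1-q}.
\]
Their sum is $\kappa_\mu$ times $P_\alpha(q,t)=m_\alpha+(1+q)(1-t)/(1-qt)$.
\end{exa}

\subsection{Proof of Theorem~\ref{thm:chev}}
Let $\CV_\mu$ be the space of families $\psi=(\psi_x)_{x\in\Waf}$ in $\bZ[\![t]\!](\!(q)\!)[P]$ such that $\psi_{xz^\xi}=q^{\langle\mu,\xi\rangle}\psi_x$. The matrix $\SR_{\gamma,k}$ acts on it if $k<\langle\mu,\gamma^\vee\rangle$. For $i\in I_{\mathrm{af}}$, we write $s=s_i$ and $\varepsilon=\be^{\alpha_i}$, and we let $\gamma_x\in\Phi$ be the finite part of $x^{-1}\alpha_i$. Then $\ell(sx)-\ell(x)=\pm1$ is the sign of $\gamma_x$.

For an alcove $A$, set $n_A(\gamma):=\lfloor\langle A,\gamma^\vee\rangle\rfloor$. Let $\CV_\mu(A)\subset\CV_\mu$ consist of the solutions of
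\begin{equation}\label{eq:rel}
\frac{t-\varepsilon}{1-\varepsilon}\,s\psi_x=\frac{(t-1)\,\varepsilon^{-n_A(\gamma_x)}}{1-\varepsilon}\,\psi_x+t^{[\gamma_x>0]}\,\psi_{sx}\qquad(i\in I_{\mathrm{af}},\ x\in\Waf).
\end{equation}
A direct substitution shows that $(\be^{x\mu})_x\in\CV_\mu(\mu-A_\circ)$.

\begin{lem}\label{lem:wall}
Let $A$ and $A'$ be adjacent alcoves lying below and above $H_{\gamma,k}$, where $k<\langle\mu,\gamma^\vee\rangle$. Then $\SR_{\gamma,k}$ maps $\CV_\mu(A')$ to $\CV_\mu(A)$.
\end{lem}

\begin{proof}
Fix $i$, and write the right side of \eqref{eq:rel} as $(M_A\psi)_x$. It suffices to prove that $s(\SR_{\gamma,k})M_{A'}=M_A\SR_{\gamma,k}$, where $s$ acts on the entries. Set $\tau:=t^{1/2}-t^{-1/2}$. After conjugation by the diagonal matrix $(t^{\ell(x)/2})_x$, we have
\[
\SR_{\gamma,k}=1-\tau\mathsf{N},\qquad M_A=t^{1/2}(\mathsf{S}+\tau\mathsf{D}_A).
\]
Here $\mathsf{N}(x,xs_b)=[xb>0]\,\be^{k\,xb}$, the matrix $\mathsf{S}$ is the permutation $x\mapsto sx$, and $\mathsf{D}_A$ is diagonal with entries $\varepsilon^{-n_A(\gamma_x)}/(1-\varepsilon)$. So we need
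\[
s(\mathsf{N})\,\mathsf{D}_{A'}=\mathsf{D}_A\mathsf{N},\qquad s(\mathsf{N})\,\mathsf{S}-\mathsf{S}\mathsf{N}=\mathsf{D}_{A'}-\mathsf{D}_A.
\]
Since $A'=s_\gamma A+k\gamma$, we have $n_{A'}(s_\gamma\gamma_x)=n_A(\gamma_x)-k\langle\gamma,\gamma_x^\vee\rangle$, which gives the first identity. In the second, the left side has the entry $([xb>0]-[sxb>0])\,\be^{k\,sxb}$ at $(x,sxs_b)$. This is nonzero only if $xb=\pm\alpha_i$, in which case $sxs_b=x$ and $\gamma_x=\pm\gamma$; the entry is then $\pm\varepsilon^{\mp k}$. These are exactly the nonzero entries of the right side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chev}]
(1) Let $\mathsf{T}_if:=(1+s)\bigl(\frac{1-t\varepsilon}{1-\varepsilon}f\bigr)-f$ be the Demazure--Lusztig operator. We show that both sides, as elements $\psi\in\CV_\mu$, have the following properties.
\begin{enumerate}
\item[(a)] If $\ell(s_ix)>\ell(x)$, then $\psi_x=\mathsf{T}_i\psi_{s_ix}$.
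\item[(b)] For $w\in W$, the weights of $\psi_w-\kappa_\mu\be^{w\mu}$ lie in $\conv(W\mu)\setminus W\mu$.
\end{enumerate}

Consider the left side. For (a), we argue as in the finite-dimensional case \cite{AMSS,MNS}. Let $L$ be the group generated by $\bT$ and the root subgroups of $\pm\alpha_i$, and let $B_L$ be its Borel subgroup with root $-\alpha_i$. The map $L\times^{B_L}\QQ(sx)\to\QQ(x)$ is proper. The preimage of the open set $C_x\sqcup C_{sx}$ is $L\times^{B_L}C_{sx}$, and it maps bijectively. So (D2), together with localization on $L/B_L=\bP^1$, gives $\chi_x(\mu)+\chi_{sx}(\mu)=(1+\mathsf{T}_i)\chi_{sx}(\mu)$.

For (b), note that $C_w$ meets the $T$-fixed locus in the open cell of $w\mathbf{P}$. By Proposition~\ref{prop:tri}, the only extremal weight of $\chi_w(\mu)$ is $w\mu$. Its coefficient is $\prod_i(1-q^{\mu_i})\,\chi_t(\mathbf{P},\mu)$, which equals $\kappa_\mu$ by \eqref{eq:lead}.

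Now consider the right side. We choose $\Gamma$ along a generic perturbation of the segment $[0,\mu]$. It crosses once, upwards, each of the hyperplanes $H_{\gamma_1,k_1},\ldots,H_{\gamma_m,k_m}$ which strictly separate $0$ from $\mu$. By Lemma~\ref{lem:wall}, the right side lies in $\CV_\mu(A_\circ)$, and \eqref{eq:rel} at $sx$ is (a).

Let $\widehat r_j$ be the affine reflection in $H_{\gamma_j,k_j}$, and set $E_j:=q^{\langle\mu,\gamma_j^\vee\rangle-k_j}t^{|\gamma_j^\vee|}$. By \eqref{eq:Rfin}, the right side for $x=w\in W$ is $\kappa_\mu$ times
\begin{equation}\label{eq:RY}
\sum_{\{j_1<\cdots<j_d\}\subset\{1,\ldots,m\}}t^{(\ell(w_d)-\ell(w)-d)/2}\;\be^{w\widehat r_{j_1}\cdots\widehat r_{j_d}(\mu)}\prod_{l=1}^d\frac{(1-t)\,E_{j_l}^{[w_{l-1}\gamma_{j_l}<0]}}{1-E_{j_l}},
\end{equation}
where $w_l:=ws_{\gamma_{j_1}}\cdots s_{\gamma_{j_l}}$. Each exponent is the endpoint of a broken line obtained by folding the segment $[0,w\mu]$, so it lies in $\conv(W\mu)$. The correspondingly folded alcove path makes $m-d$ crossings, whereas $m$ hyperplanes strictly separate $0$ from any point of $W\mu$. So the exponent lies in $W\mu$ only if $d=0$, which proves (b).

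Let $\psi$ be the difference of the two sides, and fix $w\in W$ and a strictly dominant $\xi\in Q^\vee$. The element $g:=z^{-w\xi}$ sends $wz^\xi$ to $w$, and its Coxeter length is $2|\xi|=\ell(wz^\xi)-\ell(w)$. By (a), a reduced word $g=s_{i_1}\cdots s_{i_{2|\xi|}}$ gives
\[
\psi_w=q^{\langle\mu,\xi\rangle}\,\mathsf{T}_{i_1}\cdots\mathsf{T}_{i_{2|\xi|}}\psi_w.
\]
The exponents of $\mathsf{T}_i\be^\nu$ lie on the segment $[\nu,s_i\nu]$. So this product sends $\be^\nu$ to a sum with exponents in $\conv\{g'\nu\mid g'\le g\}$, where $\le$ is the Bruhat order. Each such $g'$ has the form $w'z^{\xi'}$ with $-\xi'\in\conv(W\xi)$. For $\nu\in\conv(W\mu)\setminus W\mu$, we have $\langle\nu,\xi'\rangle>-\langle\mu,\xi\rangle$. By (b), the displayed identity thus raises the order of $\psi_w$ in $q$. Hence $\psi=0$.

(2) In (1) for $\lambda+\mu$, use the path $\Gamma$ followed by the translate by $\lambda$ of a path from $A_\circ$ to $\mu-A_\circ$. By \eqref{eq:Rdef}, translating a path by $\lambda$ conjugates its matrix by the diagonal matrix $(\be^{y\lambda})_y$. Therefore
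\[
\chi_x(\lambda+\mu)=\frac{\kappa_{\lambda+\mu}}{\kappa_\mu}\sum_y\SR_\Gamma(x,y)\,\be^{y\lambda}\chi_y(\mu).
\]
The ratio $\kappa_{\lambda+\mu}/\kappa_\mu$ is the value of $\sum_\xi b_\xi X^\xi$ at $X_i=q^{\mu_i}$, and $q^{\langle\mu,\xi\rangle}\chi_y(\mu)=\chi_{yz^\xi}(\mu)$.
\end{proof}

\begin{rema}
For strictly dominant $\mu$, adding up the cells gives $\chi_t(\mu)=\prod_i(1-q^{\mu_i})^{-1}\sum_{w\in W}\chi_w(\mu)$. The sum of \eqref{eq:RY} over $w\in W$ is the Ram--Yip formula \cite{RY} for $P_\mu(q,t)$. So Theorems~\ref{thm:ic} and~\ref{thm:chev}, combined with \cite{RY}, give a second proof of \eqref{eq:main} for these weights. Conversely, together with Theorem~\ref{thm:euler}, they give a geometric proof of the Ram--Yip formula in this case.
\end{rema}

\end{document}
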